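\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\bR{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}

\begin{document}

\title{Nonlinear wave equations with harmonizable noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the wave equation in dimension $2$ or $3$ with forcing $\sigma(u)X$, where $\sigma$ is smooth and bounded. The noise $X$ is correlated in time and in space, need not be Gaussian, and its covariance has an isolated singularity of order $a$. We prove that after one explicit counterterm is subtracted, the solutions of the mollified equations converge, globally in time, for every $a<3$. For the space-time Riesz and Bessel covariances, this is exactly the range in which the linear equation has a random field solution. The counterterm is nonlocal. We show that the usual local counterterm can fail when $a\geq 5/2$, and that in dimension $2$ it is sufficient for every $a<5/2$.
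\end{abstract}

\section{Introduction}

Consider the stochastic wave equation
\begin{equation}
\label{wave}
\frac{\partial^2u}{\partial t^2}-\Delta u=\sigma(u)X,\qquad t>0,\ x\in\bR^d,
\end{equation}
with $d\leq3$. If $X$ is a Gaussian noise which is white in time and has a non-negative spatial covariance, then (\ref{wave}) has a random field solution for every Lipschitz function $\sigma$ as soon as it has one for $\sigma=1$ (see \cite{dalang99}, \cite{MS99}). The proof rests on martingales. Balan \cite{B11} introduced the harmonizable noises, which may be correlated in time and non-Gaussian, and solved the linear problem for them. If $\Pi$ is the covariance measure of the noise, the equation with $\sigma=1$ has a random field solution if and only if
\begin{equation}
\label{lin-cond}
\int_{\bR^{d+1}}\left|\int_0^te^{-i\tau s}\frac{\sin(s|\xi|)}{|\xi|}\,ds\right|^2\Pi(d\tau,d\xi)<\infty\quad\mbox{for all }t>0.
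\end{equation}
This raises the question whether (\ref{lin-cond}) still suffices for the nonlinear equation.

For noise correlated in time, most results concern $\sigma(u)=u$. To compare them, let $a$ be the total order of the singularity of the covariance, so that $a=a_0+a_1$ for $|t|^{-a_0}|x|^{-a_1}$. Skorohod solutions were built by chaos expansions in \cite{B12} and \cite{BS17}, and under the optimal condition $a<3$ in \cite{CDST1}. Stratonovich solutions were studied in \cite{CDST2}, \cite{XChen25} and \cite{LChen26}, within the range $a<2$ where no renormalization is needed. A local pathwise theory, with a noise term linear in $u$, is developed in \cite{CLO26}. A nonlinear $\sigma$ was treated in \cite{QT07} for $d=1$, by Young integration. Wave equations which need renormalization have been solved for additive noise (e.g.\ \cite{GKO18}, \cite{deya19}) and for a time-independent noise multiplying $u$ (see \cite{GUZ20}). Nonlinear coefficients, renormalization and dimension $3$ are the three directions left open in the introduction of \cite{CDST2}. The parabolic theories \cite{hairer14} and \cite{GIP15} do not apply, since they use Schauder estimates which fail for the wave kernel.

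In this article we answer the question positively for $d=2,3$, for a class of harmonizable noises whose covariance is singular only at the origin of $\bR^{d+1}$. The main examples are
\begin{equation}
\label{examples}
\Pi(d\zeta)=|\zeta|^{a-d-1}d\zeta\quad\mbox{and}\quad\Pi(d\zeta)=(1+|\zeta|^2)^{(a-d-1)/2}d\zeta,\qquad\zeta=(\tau,\xi),
\end{equation}
for which (\ref{lin-cond}) means that $a<3$. Let $X^\eps$ be a mollification of $X$, with covariance $\gamma^\eps$, and let $G_z$ be the wave kernel with vertex $z=(t,x)$. We replace the right-hand side of (\ref{wave}) by
\begin{equation}
\label{renorm}
\sigma(u(z))X^\eps(z)-\sigma'(u(z))\int\gamma^\eps(z,y)\sigma(u(y))\,G_z(dy).
\end{equation}
Theorem \ref{main} states that {\em for every $a<3$ and every $\sigma\in C_b^4$, the solutions converge on all of $\bR_+\times\bR^d$ to a H\"older continuous field with finite moments, which does not depend on the mollifier}. Systems are included. For $d=2$, this covers space-time white noise smoothed by an arbitrarily small negative power of $1-\Delta_{t,x}$.

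In the examples (\ref{examples}), the mass $c^\eps$ of the kernel in (\ref{renorm}) diverges when $a\geq2$. The parabolic theory suggests subtracting $c^\eps\sigma'(u)\sigma(u)$ instead. Theorem \ref{local} shows that {\em this local counterterm has its own threshold}: it suffices for $d=2$ and $a<5/2$, while for $5/2\leq a<3$ there are systems for which it fails, in both dimensions. Informally, the two counterterms differ by a term like $\int\gamma^\eps(z,y)|u(z)-u(y)|^2G_z(dy)$. Since $u$ has H\"older exponent about $(3-a)/2$, this behaves like $\int_\eps^1r^{4-2a}dr$.

The proof does not rely on the regularity of $u$, which degenerates as $a\uparrow3$. We write the noise as a sum of independent blocks of dyadic sizes. The blocks within distance $r$ of $z$ change $u(z)$ by only $r^\kappa$, where $\kappa\approx2-a/2>1/2$. Thus a fourth order term at scale $r$ has size $r^{4\kappa-2}$, which is summable over scales. The second order term is removed by the counterterm, and the terms of odd order are nearly centered. Finally, finite speed of propagation turns centered terms into martingale differences, indexed by space as well as by time.

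Several ingredients come from elsewhere. Lemmas \ref{square} and \ref{integration} are versions, adapted to the light cone, of the stochastic sewing lemma \cite{le20} and the stochastic reconstruction theorem \cite{kern21}. Conditioning at an earlier time appears in \cite{MP22}, and conditional moment norms in \cite{FHL21}. Finite range decompositions are a standard tool of renormalization (see \cite{bauerschmidt13}). For $\sigma(u)=u$, the counterterm in (\ref{renorm}) is Bourret's approximation \cite{bourret62} for waves in random media. Nonlocal counterterms of a different origin are discussed in \cite{GH19}.

The results have some limits. The solution is defined as a limit of approximations, and $\sigma$ is bounded. The product measures $\Pi=\nu\times\mu$ treated in the last two sections of \cite{B11} are not covered. We also leave open the local counterterm for $d=3$ and $2\leq a<5/2$.

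Section \ref{background} recalls some properties of the wave kernel, and Section \ref{noise} introduces the noise. The main theorem is stated in Section \ref{equations}. Section \ref{blocks} contains the central estimate, from which the theorem is derived in Section \ref{convergence}. Section \ref{local-section} treats the local counterterm. The elementary lemmas are proved in two appendices.

We use the following notation. Throughout, $d\in\{2,3\}$ and $D=d+1$. A point $z\in\bR^D$ is written $(t_z,x_z)$, and $\Gamma(z)=\{y;\,|x_y-x_z|\leq t_z-t_y\}$ is its backward cone. We set $\cC_T=\Gamma((T,0))\cap\{t\geq0\}$. The Fourier transform is $\cF$, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$. A function is in $C_b^k$ if it is bounded, with bounded continuous derivatives up to order $k$. A dyadic number is one of $1,1/2,1/4,\ldots$

\section{Background}
\label{background}

The fundamental solution $G(t,\cdot)$ of the wave equation has Fourier transform $\sin(t|\xi|)/|\xi|$. It is a positive measure of mass $t$, carried by $\{|x|\leq t\}$. For $d=2$ its density is $(2\pi)^{-1}(t^2-|x|^2)^{-1/2}$. We define the operator $\cG$ and the measure $G_z$ by
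$$\cG f(z)=\int f\,dG_z=\int_0^{t_z}\int_{\bR^d}f(t,x_z-x)\,G(t_z-t,dx)\,dt,$$
with $G_z=0$ if $t_z\leq0$. Then $G_z$ is carried by $\Gamma(z)$, and
\begin{equation}
\label{mass}
G_z\{y;\,t_y\geq t_z-r\}\leq r^2/2.
\end{equation}

For a signed measure $\mu(dt,dx)=\mu_t(dx)dt$ and $h>0$, let
$$M_h(t)=h^{-1}\Big(\sum_q|\mu_t|(q)^2\Big)^{1/2},$$
where $q$ runs over the cubes of the grid $h\mathbb{Z}^d$. The next two lemmas are proved in Appendix A.

\begin{lemma}
\label{kernel}
Let $0\leq t\leq t_z$.

(i) If $\mu=G_z$, then $M_h(t)^2\leq C\{1+\log_+((t_z-t)/h)\}$.

(ii) If $d=2$, $t_{z'}\leq t_z$ and $\mu=G_z-G_{z'}$, then
$$|\mu_t|(\bR^2)\leq C(t_z-t)^{1/2}|z-z'|^{1/2}\quad\mbox{and}\quad M_h(t)^2\leq C|z-z'|/h.$$
\end{lemma}

\begin{lemma}
\label{lower}
Suppose that $\Pi(d\zeta)\geq c|\zeta|^{a-D}d\zeta$ on $\{|\zeta|\geq1\}$, for some $c>0$.

(i) If $a\geq3$, then (\ref{lin-cond}) fails.

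(ii) There is $c'>0$ such that $\int|\cF(G_z-G_y)|^2d\Pi\geq c'(t_z-t_y)^{3-a}$ whenever $1/2\leq t_z\leq1$, $y\in\Gamma(z)$ and $0<t_z-t_y<c'$.
\end{lemma}

\section{The noise}
\label{noise}

Let $\Lambda(dr,dy)=r^{-D-1}dr\,dy$ on $(0,\infty)\times\bR^D$. Fix a symmetric real L\'evy process with unit variance and finite moments of all orders, for instance a Brownian motion. Let $W$ be the independently scattered random measure for which $W(B)$ has the law of this process at time $\Lambda(B)$. Let $(\phi_r)_{r>0}$ be a measurable family of smooth real functions supported in the unit ball of $\bR^D$, each derivative being bounded uniformly in $r$.

\begin{definition}
{\rm Let $0<a<D$ and $f_{r,y}(z)=r^{-a/2}\phi_r((z-y)/r)$. A {\em noise of order $a$} is a random distribution of the form
\begin{equation}
\label{def-X}
X(\varphi)=\int\Big(\int_{\bR^D}f_{r,y}(z)\varphi(z)dz\Big)W(dr,dy).
\end{equation}}
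\end{definition}

This distribution is stationary. By Plancherel's theorem, $E|X(\varphi)|^2=\int|\cF\varphi|^2d\Pi$, where $\Pi$ has the density
\begin{equation}
\label{density}
(2\pi)^{-D}\int_0^\infty|\cF\phi_r(r\zeta)|^2r^{D-a-1}dr\leq C|\zeta|^{a-D}.
\end{equation}
In the terminology of \cite{B11}, $X$ is a harmonizable noise with covariance measure $\Pi$.

\begin{example}
\label{riesz}
{\rm If $\phi_r=\phi\neq0$ is radial, then (\ref{density}) equals $c|\zeta|^{a-D}$. The covariance is a positive multiple of the Riesz kernel $|z|^{-a}$.}
\end{example}

\begin{example}
\label{bessel}
{\rm Let $\phi\neq0$ be a radial test function on the unit ball of $\bR^{D+1}$, and $\phi_r(z)=\int\phi(z,v)\cos(rv)dv$. Then $\cF\phi_r(r\zeta)=\cF\phi(r\zeta,r)$, and (\ref{density}) equals $c(1+|\zeta|^2)^{(a-D)/2}$. The covariance is a Bessel kernel. If $W$ is Gaussian, $d=3$ and $a=2$, then $X$ is the massive free field on $\bR^4$.}
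\end{example}

We now cut $X$ into independent pieces. Fix $T\geq1$ and a bounded set of test functions supported in the unit ball and of integral one. If $\psi$ is in this set, we call $2^{nD}\psi(2^n\cdot)$ a {\em mollifier of level $n$}. Let $n\geq4$, and let $\psi^0,\psi^1$ be two such mollifiers. For a dyadic cube $Q\subset\bR^D$ of side $2^{-j}$, consider the region
$$(2^{-j-1},2^{-j}]\times Q\quad\mbox{if }4\leq j<n,\qquad(0,2^{-n}]\times Q\quad\mbox{if }j=n.$$
We index these regions by $i$, and let $Y_i$ be given by (\ref{def-X}) with the integral restricted to region $i$. Let $\ell_i=2^{3-j}$, and let $S_i$ be the open neighborhood of $Q$ of radius $3\cdot2^{-j}$. Then ${\rm diam}\,S_i\leq\ell_i$, and $Y_i*\psi^0$, $Y_i*\psi^1$ are supported within distance $2\cdot2^{-j}$ of $Q$. We keep only those $i$ for which $S_i$ meets $\cC_T$.

The remaining region $\{r>1/16\}$ gives a smooth field. We multiply it by a test function equal to $1$ within distance $1$ of $\cC_T$, and obtain one more piece $Y_i$, with $\ell_i=1$ and $S_i=\bR^D$.

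The pieces are independent and symmetric. We measure their size by
$$\Theta_i=\ell_i^{a/2}\big(\sup|Y_i|+\ell_i\sup|\nabla Y_i|\big).$$
When $j=n$, we take instead the sum of this expression for $Y_i*\psi^0$ and $Y_i*\psi^1$. The next lemma is proved in Appendix B.

\begin{lemma}
\label{moments}
For every $q<\infty$, $\|\Theta_i\|_q$ is bounded uniformly in $i$ and $n$.
\end{lemma}

\section{Equations with multiplicative noise}
\label{equations}

Let $\sigma:\bR^m\to\bR^m$ be in $C_b^4$, with Jacobian matrix $\sigma'$. Let $w_0$ be the solution of the free wave equation with the given non-random initial conditions. We only assume that $w_0$ is of class $C^1$. For a kernel $\gamma$, set
$$Z(\gamma,u)(z)=\sigma'(u(z))\int\gamma(z,y)\sigma(u(y))\,G_z(dy).$$
Let $\varphi$ be a test function on $\bR^D$ of integral one, $\varphi_\eps=\eps^{-D}\varphi(\cdot/\eps)$, $X^\eps=X*\varphi_\eps$ and $\gamma^\eps(z,y)=E[X^\eps(z)X^\eps(y)]$. By Picard iteration on each cone $\cC_T$, the equation
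\begin{equation}
\label{mild}
u^\eps=w_0+\cG\big[\sigma(u^\eps)X^\eps-Z(\gamma^\eps,u^\eps)\big]
\end{equation}
has a unique continuous solution on $\bR_+\times\bR^d$.

\begin{definition}
{\rm A random field $u$ is the {\em renormalized solution} of (\ref{wave}) if, for every choice of $\varphi$, $u^\eps\to u$ in probability as $\eps\to0$, uniformly on compact sets.}
\end{definition}

If $\sigma$ is constant, the counterterm vanishes and this is the solution of \cite{B11}.

\begin{theorem}
\label{main}
Let $d\in\{2,3\}$, let $X$ be a noise of order $a<3$, and let $\sigma\in C_b^4$. Then (\ref{wave}) has a renormalized solution $u$ on $\bR_+\times\bR^d$. Moreover, for all $T,p<\infty$ and $\alpha<\alpha_0:=\min(1,3-a)/2$:

(i) $u^\eps\to u$ in probability in the H\"older space $C^\alpha(\cC_T)$;

(ii) $\sup_{z\in\cC_T}\|u(z)\|_p<\infty$, and $\sup_{z\in\cC_T}\|u^\eps(z)-u(z)\|_p\to0$;

(iii) the map $w_0\mapsto u$ is continuous, from locally uniform convergence to convergence in the norms of (ii).
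\end{theorem}

The proof occupies the next two sections. The range of $a$ cannot be enlarged.

\begin{corollary}
Let $a>0$, and let $X$ be a centered Gaussian noise with one of the covariance measures (\ref{examples}). The following are equivalent:

(a) the linear equation has a random field solution, i.e.\ (\ref{lin-cond}) holds;

(b) $a<3$;

(c) equation (\ref{wave}) has a renormalized solution for every $\sigma\in C_b^4$.
\end{corollary}

\noindent{\bf Proof:} Lemma \ref{lower}.(i) shows that (a) implies (b). Theorem \ref{main} and Examples \ref{riesz} and \ref{bessel} show that (b) implies (c). If (c) holds, take $\sigma=1$. The Gaussian variables $\cG X^\eps(z)$ converge in probability, so their variances are bounded, and Fatou's lemma gives (\ref{lin-cond}). $\Box$

\section{Equations with block noise}
\label{blocks}

Fix $T\geq1$, $p\geq6$ and $\kappa\in(1/2,1)$. Choose $\beta\in[2,3)$ such that
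\begin{equation}
\label{beta}
(\beta+1)\kappa>2>\beta\kappa,
\end{equation}
taking $\beta=2$ if $\kappa>2/3$. Let $L\geq1$ and $\eta>0$, and set
$$e_r=Lr^\kappa.$$
From now on, constants $C$ do not depend on $L$, $\eta$ or the number of blocks. Constants $C_L$ may depend on $L$. In order to compare solutions, we let all data depend on a real parameter $\theta$. A dot denotes the derivative in $\theta$.

\begin{definition}
{\rm A {\em block noise} is a finite family of independent random continuous functions $X_i$ on $\bR^D$, each symmetric in law and of class $C^1$ in $\theta$ for the supremum norm. Block $i$ has a dyadic {\em scale} $\ell_i$ and vanishes outside an open set $S_i$, both non-random and independent of $\theta$. We require that:\\
(a) $S_i=\bR^D$ if $\ell_i=1$, and ${\rm diam}\,S_i\leq\ell_i$ otherwise;\\
(b) each point lies in at most $C$ sets $S_i$ of any given scale;\\
(c) $|X_i|+\eta^{-1}|\dot X_i|\leq Ce_{\ell_i}\ell_i^{-2}$.}
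\end{definition}

We reveal block $i$ at time
$$s_i=\inf\{t_z;\,z\in S_i\}-\ell_i,$$
slightly before it starts to act. Let $E_s$ denote integration over the blocks with $s_i\geq s$, the others being frozen. Then $E_sE_{s'}=E_{s\wedge s'}$ and $E_{-\infty}=E$. The definition of $s_i$ has two consequences. First,
\begin{equation}
\label{geom1}
\ell_i<t_z-s_i\leq2\ell_i\qquad\mbox{if }z\in S_i\mbox{ and }\ell_i<1.
\end{equation}
Second, if $S_i$ meets $\Gamma(y)$ and $s_i\geq t_y-h$, then
\begin{equation}
\label{geom2}
\ell_i<h\quad\mbox{and}\quad S_i\subset\{(t,x);\ t>t_y-h,\ |x-x_y|\leq2h\}.
\end{equation}

A measurable random field $\Psi$ is {\em causal} if $\Psi(y)$ depends only on the blocks for which $S_i$ meets $\Gamma(y)$. By (\ref{geom2}), we then have $E_{t_y-h}\Psi(y)=\Psi(y)$ for all $h\leq\min_i\ell_i$. The fields in this section and their $\theta$-derivatives are assumed to be bounded by non-random constants, which do not enter the estimates.

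Given a causal field $u$, we set
$$\gamma_i(z,y)=E[X_i(z)X_i(y)],\qquad Z_i=Z(\gamma_i,u),\qquad\Phi_i=\sigma(u)X_i-Z_i.$$
In this section, $X$ and $\Phi$ denote the sums over all blocks. A subscript $<h$ or $\geq h$ restricts a sum to the blocks with $\ell_i<h$ or $\ell_i\geq h$.

\begin{theorem}
\label{estimate}
Let $u$ and $w$ be causal fields on $[0,T]\times\bR^d$ with $u=w+\cG\Phi$. Fix $\theta$, and let $\omega$ be a non-decreasing function with $\omega(t_z)\geq\eta+\|\dot u(z)\|_p$ for all $z$. Assume that whenever $e_r\leq1$,
\begin{equation}
\label{W}
\|(1-E_{t_z-r})w(z)\|_\infty+\omega(t_z)^{-1}\|(1-E_{t_z-r})\dot w(z)\|_p\leq Ce_r^\beta.
\end{equation}
Let $\mu=\mu_t(dx)dt$ be carried by the product of $[0,T]$ and a ball of radius $2T$. Then
\begin{align}
\label{est1}
\Big\|\int\Phi\,d\mu\Big\|_p&\leq CL^{2/\kappa}|\mu|(\bR^D)+CL\sum_hh^{\kappa-1/2}\|M_h\|_{L^2(0,T)},\\
\label{est2}
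\Big\|\int\dot\Phi\,d\mu\Big\|_p&\leq C_L\sum_hh^{\kappa-1/2}\|M_h\,\omega\|_{L^2(0,T)},
\end{align}
where the sums run over the dyadic numbers $h\geq\min_i\ell_i$.
\end{theorem}

We prove the theorem through a series of lemmas. The first one is where finite speed of propagation is used.

\begin{lemma}
\label{square}
Let $s\in[-\infty,\infty)$ and $h>0$. Let $\Psi$ be causal, with $E_{(t_y-h)\vee s}\Psi(y)=0$ and $(E_s|\Psi(y)|^p)^{1/p}\leq A(t_y)$ for all $y$, where $A$ is non-random. Then
$$\Big(E_s\Big|\int\Psi\,d\mu\Big|^p\Big)^{1/p}\leq Ch^{3/2}\|AM_h\|_{L^2(0,T)}.$$
\end{lemma}

\noindent{\bf Proof:} Divide the cubes of the grid $h\mathbb{Z}^D$ into $6^D$ classes according to their indices modulo $6$. It suffices to treat one class. Order its cubes by time, and arbitrarily within each time layer.

Let $y\in Q$, and let $y'$ lie in a cube which precedes $Q$. Either $t_{y'}\leq t_y-h$, or $|t_y-t_{y'}|\leq h$ and $|x_y-x_{y'}|\geq5h$. In both cases $\Gamma(y')$ misses the set in (\ref{geom2}). Therefore, if we condition on the blocks with $s_i<s$ and on all blocks which meet these cones $\Gamma(y')$, we still integrate every block with $s_i\geq(t_y-h)\vee s$ on which $\Psi(y)$ depends. This conditional expectation of $\Psi(y)$ is thus zero.

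It follows that the variables $\int_Q\Psi d\mu$ are martingale differences under $E_s$. By the inequalities of Burkholder and Minkowski, the square of the conditional $L^p$-norm of their sum is at most
$$C\sum_{Q=I\times q}\Big(\int_IA(t)|\mu_t|(q)dt\Big)^2\leq Ch\int A(t)^2\sum_q|\mu_t|(q)^2dt.\qquad\Box$$

We estimate a variable and its derivative together. Fix $t_*\leq T$, write $\omega=\omega(t_*)$, and consider only points with time at most $t_*$. Define
$$[F]_s=\big\|(E_s|F|^p)^{1/p}\big\|_\infty+\omega^{-1}\|\dot F\|_p,\qquad[F]=\|F\|_\infty+\omega^{-1}\|\dot F\|_p.$$
We write $F=O(A)$ if $[F]\leq CA$.

\begin{lemma}
\label{rules}
(i) $[E_sF]\leq[F]_s\leq[F]$, and $[E_{s'}F]_s\leq[F]_s$ for $s'\geq s$.

(ii) $[F_1F_2]\leq[F_1][F_2]$, and $[E_s(F_1\cdots F_l)]\leq\prod_j[F_j]_s$ for $l\leq6$.

(iii) $[FX_i(y)]_s\leq Ce_{\ell_i}\ell_i^{-2}[F]_s$.

(iv) Suppose that $\|\dot F\|_p\leq C\omega$. If $g\in C_b^1$, then $[g(F)]\leq C$. If $g\in C_b^2$ and $F=E_sF$, then $[g(F_1)-g(F)]_s\leq C[F_1-F]_s$.
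\end{lemma}

\noindent{\bf Proof:} Parts (i) and (ii) follow from the product rule and the conditional Jensen and H\"older inequalities. Part (iii) holds because $\eta\leq\omega$. The first claim of (iv) is the chain rule. For the second, the derivative of $g(F_1)-g(F)$ is bounded by $C|\dot F_1-\dot F|+C|F_1-F||\dot F|$, and $E(|F_1-F|^p|\dot F|^p)=E(|\dot F|^pE_s|F_1-F|^p)$. $\Box$

\vspace{2mm}

In particular, $\gamma_i=O(e_{\ell_i}^2\ell_i^{-4})$, and $Z_i=O(e_{\ell_i}^2\ell_i^{-2})$ by (\ref{mass}). Since $\kappa<1$, summing over scales gives
\begin{equation}
\label{trivial}
X_{\geq h}(z)=O(e_hh^{-2}),\qquad Z_{\geq h}(z)=O(e_h^2h^{-2}).
\end{equation}

\begin{lemma}
\label{integration}
Let $r=t_z-s\in(0,1]$. Let $\Psi$ be causal, with $[E_{t_y-h}\Psi(y)]_s\leq Ah^{\kappa-2}$ for all $y\in\Gamma(z)$ and all dyadic $h<t_y-s$. Then
$$[(1-E_s)\cG\Psi(z)]_s\leq CAr^\kappa.$$
\end{lemma}

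\noindent{\bf Proof:} We have $(1-E_s)\Psi=\sum_{h<r}\Psi_h$, where $h$ is dyadic and
$$\Psi_h(y)=1_{\{h<t_y-s\}}\big(E_{t_y-h}-E_{(t_y-2h)\vee s}\big)\Psi(y).$$
Apply Lemma \ref{square}, with $2h$ in place of $h$, to $\Psi_h$. Apply it also to $\dot\Psi_h$, with $-\infty$ in place of $s$. By Lemma \ref{kernel}.(i),
$$[\cG\Psi_h(z)]_s\leq CAh^{\kappa-1/2}r^{1/2}\{1+\log(r/h)\}^{1/2}.$$
We sum over $h<r$, using $\kappa>1/2$. $\Box$

\vspace{2mm}

The heart of the argument is the following bound, proved by induction on the dyadic number $h$:
$$(H_h)\qquad\qquad[E_{t_z-h}\Phi_{<h}(z)]\leq e_h^\beta h^{-2}\quad\mbox{for all }z.$$
If $e_h\leq1$, then $(H_h)$ and (\ref{trivial}) imply that
\begin{equation}
\label{cond-Phi}
E_{t_z-h}\Phi(z)=O(e_hh^{-2}).
\end{equation}
In the next three lemmas we assume that $e_h\leq1$ and that $(H_{h'})$ holds for every dyadic $h'<h$.

\begin{lemma}
\label{expansion}
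Let $r=t_z-s\in(0,h]$ and $N=\cG\big(\sigma(E_su)(X-E_sX)\big)$. Then
$$[u(z)-E_su(z)]_s\leq Ce_r,\qquad[u(z)-E_su(z)-N(z)]_s\leq Ce_r^2.$$
\end{lemma}

\noindent{\bf Proof:} The first bound follows from (\ref{W}), (\ref{cond-Phi}) at the scales $h'<h$, and Lemma \ref{integration} with $A=CL$.

For the second, let $\Psi=\Phi-\sigma(E_su)X$, so that $u-E_su-N=(1-E_s)(w+\cG\Psi)$. Let $h'<t_y-s$ be dyadic. By (\ref{geom1}), $E_{t_y-h'}\{\sigma(E_su(y))X_{<h'}(y)\}=0$. Hence
$$E_{t_y-h'}\Psi(y)=E_{t_y-h'}\big\{\Phi_{<h'}+(\sigma(u)-\sigma(E_su))X_{\geq h'}-Z_{\geq h'}\big\}(y).$$
By $(H_{h'})$, the first bound, Lemma \ref{rules} and (\ref{trivial}), its norm $[\,\cdot\,]_s$ is at most
$$C(e_{h'}^\beta+e_re_{h'}+e_{h'}^2)h'^{-2}\leq Ce_rL\,h'^{\kappa-2}.$$
We conclude by Lemma \ref{integration} and (\ref{W}). $\Box$

\vspace{2mm}

The next lemma shows what the counterterm does.

\begin{lemma}
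\label{one-block}
Let $z\in S_i$, $\ell=\ell_i<h$ and $s=s_i$. Then
\begin{equation}
\label{third}
E_s\Phi_i(z)=\int_{t_y>s+\ell}G_z(dy)\int G_y(dy')\,\gamma_i(z,y')\,g(E_su)\,E_sX_{\geq\ell}(y)+O(e_\ell^{\beta+1}\ell^{-2}),
\end{equation}
where $g(u)=\sigma'(u(z))\sigma'(u(y))\sigma(u(y'))$.
\end{lemma}

\noindent{\bf Proof:} Write $e=e_\ell$, $\bar u=E_su$ and $\tilde u=u-\bar u$. By (\ref{geom1}), $t_z-s\leq2\ell\leq h$. Lemma \ref{expansion} gives, at every point of $\Gamma(z)$,
$$[\tilde u]_s+[N]_s\leq Ce,\qquad[\tilde u-N]_s\leq Ce^2.$$
(Both $\tilde u$ and $N$ vanish up to time $s$.) Call a variable {\em odd} if it changes sign when all blocks with $s_j\geq s$ do. The variables $N$, $X_i$ and $X_{\geq\ell}-E_sX_{\geq\ell}$ are odd. By symmetry, $E_s$ annihilates a product of three odd variables. Below, the integral remainders in Taylor's formula around $\bar u$ are estimated by Lemma \ref{rules}.(ii) and (iv).

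{\em Step 1.} Expand $\sigma'(u(z))\sigma(u(y))$ to first order. Since $E_s\tilde u=0$,
\begin{equation}
\label{step1}
E_sZ_i(z)=Z(\gamma_i,\bar u)(z)+O(e^4\ell^{-2}).
\end{equation}

{\em Step 2.} Expand $\sigma(u(z))$ to second order, multiply by $X_i(z)$ and apply $E_s$. The constant term gives zero. In the quadratic term, replacing $\tilde u$ by $N$ costs $O(e^4\ell^{-2})$, and what remains is zero by symmetry. The cubic remainder is also $O(e^4\ell^{-2})$. Hence
\begin{equation}
\label{step2}
E_s\{\sigma(u(z))X_i(z)\}=\sigma'(\bar u(z))\,E_s\{u(z)X_i(z)\}+O(e^4\ell^{-2}).
\end{equation}

{\em Step 3.} We insert the equation for $u$. If $t_y\leq s+\ell$, then $\Gamma(y)$ misses $S_i$, so $\Phi(y)$ does not depend on $X_i$. Using (\ref{W}), we obtain
\begin{equation}
\label{step3}
E_s\{u(z)X_i(z)\}=\int_{t_y>s+\ell}E_s\{\Phi(y)X_i(z)\}G_z(dy)+O(e^{\beta+1}\ell^{-2}).
\end{equation}
The region of integration has mass at most $\ell^2$. On it, we split $\Phi$ into $\Phi_{<\ell}$, $-Z_{\geq\ell}$ and $\sigma(u)X_{\geq\ell}$.

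Since $s_i<t_y-\ell$, the block $X_i$ is frozen by $E_{t_y-\ell}$. Therefore $(H_\ell)$ gives
$$E_s\{\Phi_{<\ell}(y)X_i(z)\}=E_s\{X_i(z)E_{t_y-\ell}\Phi_{<\ell}(y)\}=O(e^{\beta+1}\ell^{-4}).$$

Next, $E_s\{Z(\gamma_j,\bar u)(y)X_i(z)\}=0$ for every $j$. Subtracting this term gains a factor $e$, by Lemma \ref{rules}.(iv). Summing over $\ell_j\geq\ell$ as in (\ref{trivial}), we get
$$E_s\{Z_{\geq\ell}(y)X_i(z)\}=O(e^4\ell^{-4}).$$

Finally, in $E_s\{\sigma(u(y))X_{\geq\ell}(y)X_i(z)\}$ we replace $\sigma(u)$ by $\sigma(\bar u)+\sigma'(\bar u)N$, at a cost $O(e^4\ell^{-4})$. The first term gives $\sigma(\bar u(y))\gamma_i(z,y)$, by independence. In the second, symmetry allows us to replace $X_{\geq\ell}(y)$ by $E_sX_{\geq\ell}(y)$, and
$$E_s\{N(y)X_i(z)\}=\int\sigma(\bar u(y'))\gamma_i(z,y')\,G_y(dy').$$

We substitute these expressions in (\ref{step3}) and (\ref{step2}). Since $\gamma_i(z,y)=0$ for $t_y\leq s+\ell$, the term $\sigma(\bar u(y))\gamma_i(z,y)$ contributes exactly $Z(\gamma_i,\bar u)(z)$, which cancels with (\ref{step1}). What remains is (\ref{third}). $\Box$

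\begin{lemma}
\label{gain}
For every $z$, $E_{t_z-h}\Phi_{<h}(z)=O(e_h^3h^{-2})$.
\end{lemma}

\noindent{\bf Proof:} We keep the notation of Lemma \ref{one-block}. Since $s\geq t_z-h$, we may compute $E_{t_z-h}\Phi_i(z)$ by applying $E_{t_z-h}$ to (\ref{third}). The factor $E_sX_{\geq\ell}(y)$ is the sum of $X_j(y)$ over the blocks with $y\in S_j$, $\ell_j\geq\ell$ and $s_j<s$. As $t_y>t_z-\ell$, relation (\ref{geom1}) shows that $t_z-s_j\leq3\ell_j$, unless $\ell_j=1$.

The blocks with $s_j<t_z-h$ thus have $\ell_j>h/3$. Their total contribution to $g(E_su)E_sX_{\geq\ell}(y)$ is $O(e_hh^{-2})$.

If $t_z-h\leq s_j<s$, we apply $E_{s_j}$ first:
$$E_{s_j}\{g(E_su)X_j(y)\}=E_{s_j}\{(g(E_su)-g(E_{s_j}u))X_j(y)\}.$$
By Lemma \ref{expansion}, $[E_su-E_{s_j}u]_{s_j}\leq[u-E_{s_j}u]_{s_j}\leq Ce_{\ell_j}$ on $\Gamma(z)$. So this term is $O(e_{\ell_j}^2\ell_j^{-2})$, and the sum over $j$ is $O(e_\ell^2\ell^{-2})$.

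In (\ref{third}), both $t_y$ and $t_{y'}$ exceed $t_z-\ell$. By (\ref{mass}), the double integral of $[\gamma_i(z,y')]$ is at most $Ce_\ell^2$. Therefore
$$E_{t_z-h}\Phi_i(z)=O\big(e_\ell^2e_hh^{-2}+e_\ell^{\beta+1}\ell^{-2}\big).$$
We sum over the blocks with $z\in S_i$ and $\ell_i<h$. By (\ref{beta}) both series are dominated by their last terms, and $e_h^{\beta+1}\leq e_h^3$. $\Box$

\vspace{2mm}

\noindent{\bf Proof of Theorem \ref{estimate}:} Let $C$ be the constant of Lemma \ref{gain}, and choose $c\leq1/2$ with $Cc^{3-\beta}\leq1$. Let $h_0$ be the largest dyadic number with $e_{h_0}\leq c$. The bound $(H_h)$ is trivial for $h\leq\min_i\ell_i$. By Lemma \ref{gain} and induction, it holds for all $h\leq h_0$, and so does (\ref{cond-Phi}). At a point $y$ we use this with $t_*=t_y$. Now write
$$\Phi(y)=E_{t_y-h_0}\Phi(y)+\sum_{\min\ell_i<h\leq h_0}\big(E_{t_y-h/2}-E_{t_y-h}\big)\Phi(y).$$
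The first term is $O(h_0^{-2})=O(L^{2/\kappa})$, and we integrate it by Minkowski's inequality. For (\ref{est2}), note that $|\mu_t|(\bR^d)\leq CM_1(t)$. The term of index $h$ is $O(Lh^{\kappa-2})$, and we apply Lemma \ref{square} with $s=-\infty$ to it and to its derivative. $\Box$

\section{Convergence of the approximations}
\label{convergence}

We now prove Theorem \ref{main}. The solution on $\cC_T$ depends only on the data on $\cC_T$, so we may assume that $w_0$ has compact support. Fix $\vartheta\in(0,\alpha_0)$, and choose $\kappa>1/2$ and $\delta_0>0$ with
\begin{equation}
\label{exponents}
\kappa+\vartheta+\delta_0=\min(1,2-a/2).
\end{equation}

{\em Step 1. Truncation.} Let $\psi^0,\psi^1$ be mollifiers of level $n$, and $\psi^\theta=(1-\theta)\psi^0+\theta\psi^1$. With the notation of Section \ref{noise}, let $I_i$ be the indicator of $\{\Theta_i\leq L\ell_i^{-\delta_0}\}$, and set $X_i=I_i\,(Y_i*\psi^\theta)$. These blocks are independent and symmetric. By (\ref{exponents}),
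$$|X_i|\leq Ce_{\ell_i}\ell_i^{\vartheta-2},\qquad|\nabla X_i|+2^n|\dot X_i|\leq Ce_{\ell_i}\ell_i^{\vartheta-3}\leq C2^{n(1-\vartheta)}e_{\ell_i}\ell_i^{-2}.$$
On $\cC_T\times\cC_T$, the covariance of the original noise mollified by $\psi^\theta$ is $\sum_i\gamma_i+k$, where
$$k(z,y)=\sum_iE\big[(1-I_i)(Y_i*\psi^\theta)(z)(Y_i*\psi^\theta)(y)\big].$$
By Lemma \ref{moments}, $E[(1-I_i)\Theta_i^2]\leq C\ell_i^{a+2}$. Hence $|k|+|\nabla k|+2^n|\dot k|\leq C$.

Let $U$ be the solution on $[0,T]\times\bR^d$ of
\begin{equation}
\label{truncated}
U=w+\cG\Phi,\qquad w=w_0-\cG Z(k,U),
\end{equation}
where $\Phi$ is built from $U$ and the blocks $X_i$. This is a Volterra equation, whose nonlinearity is Lipschitz and $C^1$ for the supremum norm, with non-random bounds. Picard iteration shows that $U$ is causal, bounded, and $C^1$ in $\theta$ with bounded derivative. If all $I_i$ equal $1$, then $U$ coincides on $\cC_T$ with the solution of (\ref{mild}) for the mollifier $\psi^\theta$.

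{\em Step 2. Uniform bounds.} We use three deformations of the data $(X_i,k,w_0)$:
\begin{itemize}
\item[(A)] the change of mollifier above, with $\eta=2^{-n\vartheta}$;
\item[(B)] for a fixed mollifier, translation of all data by a small amount $\theta$ in a spatial direction, with $\eta=2^{n(1-\vartheta)}$;
\item[(C)] for a fixed mollifier, linear interpolation between two functions $w_0$ and $\tilde w_0$, with $\eta=\sup|w_0-\tilde w_0|$.
\end{itemize}
In each case we have a block noise, and $|\dot k|+|\dot w_0|\leq C\eta$.

Let $\omega(t)=\eta+\sup_{t_z\leq t}\|\dot U(z)\|_p$. Then $Z(k,U)=O(1)$. This field is causal, so only the times after $t_z-r$ contribute to $(1-E_{t_z-r})w(z)$. By (\ref{mass}) and (\ref{beta}), the left-hand side of (\ref{W}) is at most $Cr^2\leq Ce_r^\beta$. Theorem \ref{estimate} with $\mu=G_z$ and Lemma \ref{kernel}.(i) now give
\begin{equation}
\label{apriori}
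\|U(z)\|_p\leq\sup|w_0|+CL^4
\end{equation}
and $\omega(t)^2\leq C\eta^2+C_L\int_0^t\omega(s)^2ds$. By Gronwall's lemma,
\begin{equation}
\label{stability}
\|\dot U(z)\|_p\leq C_L\eta.
\end{equation}

In case (B), this reads $\|\nabla_xU(z)\|_p\leq C_L2^{n(1-\vartheta)}$. The time derivative obeys the same bound. Indeed, differentiating the identity $\int f(x)G(t,dx)=t\int f(tx)G(1,dx)$, we find
$$\partial_t\cG f(z)=\int\frac{f(y)}{t_z-t_y}\,G_z(dy)+\sum_{j=1}^d\int\partial_{x_j}f\,d\mu^j,\qquad|\mu^j|\leq G_z.$$
Take $f=\Phi$. The last $d$ terms are bounded by (\ref{est2}), in case (B). For the measure in the first term,
$$M_h(t)^2\leq C\min\{h^{-2},(t_z-t)^{-2}\log(2T/h)\}.$$
So (\ref{est1}) bounds that term by $C_L\sum_{h\geq2^{-n}}h^{\kappa-1}\log(2T/h)\leq C_L2^{n/2}$, which suffices since $\vartheta<1/2$. For $f=Z(k,U)$ we use Minkowski's inequality.

{\em Step 3. The limit.} Let $(\psi_n)_{n\geq4}$ be such that $\psi_n$ and $\psi_{n+1}$ are both of level $n$. Let $u_n$ solve (\ref{mild}) with the mollifier $\psi_n$. Apply the preceding steps to each pair $(\psi_n,\psi_{n+1})$, and let $\Omega_L$ be the event that all the indicators $I_i$, for all $n$, equal $1$. The indicators with $j<n$ do not depend on $n$, so there are at most $C\ell^{-D}$ of scale $\ell$ altogether. By Lemma \ref{moments},
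\begin{equation}
\label{bad}
P(\Omega_L^c)\leq C_qL^{-q}\quad\mbox{for every }q.
\end{equation}

Let $d_n=1_{\Omega_L}(u_{n+1}-u_n)$. By Step 2, for $z,z'\in\cC_T$,
$$\|d_n(z)\|_p\leq C_L2^{-n\vartheta},\qquad\|d_n(z)-d_n(z')\|_p\leq C_L2^{-n\vartheta}\min(1,2^n|z-z'|).$$
Since $p$ is arbitrary, Kolmogorov's criterion gives $\sum_nE\|d_n\|_{C^\alpha(\cC_T)}<\infty$ for $\alpha<\vartheta$. Letting $L\to\infty$, we see that $u_n$ converges a.s.\ in $C^\alpha(\cC_T)$.

Decompose $\Omega$ according to the first $j$ for which $\Omega_{2^j}$ occurs. By (\ref{apriori}) with exponent $2p$, (\ref{bad}) and H\"older's inequality, $\|u_n(z)\|_p$ is bounded uniformly in $n$ and $z\in\cC_T$, for every $p$. Consequently $\|1_{\Omega_L^c}u_n(z)\|_p\to0$ as $L\to\infty$, uniformly in $n$ and $z$. This gives the convergence in (ii) along $(\psi_n)$. Together with (\ref{stability}) in case (C), it also gives (iii).

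Finally, by rescaling $\eps$ we may assume that $\varphi$ is supported in the unit ball. We may then take $\psi_n=\varphi_{\eps_n}$ for any $\eps_n\in(2^{-n-1},2^{-n}]$. Two such sequences, even for different functions $\varphi$, can be interlaced, so they have the same limit. Every sequence $\eps\to0$ has a subsequence contained in some $(\eps_n)$. This proves Theorem \ref{main}. $\Box$

\section{The local counterterm}
\label{local-section}

Let $c^\eps(t_z)=\int\gamma^\eps(z,y)G_z(dy)=E[X^\eps(z)\cG X^\eps(z)]$. In this section we consider the equation
\begin{equation}
\label{mild-local}
v^\eps=w_0+\cG\big[\sigma(v^\eps)X^\eps-c^\eps\sigma'(v^\eps)\sigma(v^\eps)\big].
\end{equation}

\begin{theorem}
\label{local}
(i) Let $d=2$, let $X$ be a noise of order $a<5/2$, and let $\sigma\in C_b^4$. Then $v^\eps$ converges in probability, uniformly on compact subsets of $\bR_+\times\bR^2$, to a limit which does not depend on $\varphi$.

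(ii) Let $d\in\{2,3\}$ and $5/2\leq a<3$. Let $X$ be the Gaussian noise of Example \ref{riesz}, $w_0=0$ and $\varphi\geq0$. There is $\sigma\in C_b^4(\bR^4;\bR^4)$ such that $v^\eps(1,0)$ is not tight along any sequence $\eps\to0$.
\end{theorem}

\noindent{\bf Proof of (i):} In (\ref{exponents}) we can now take $\kappa>3/4$, with $\vartheta$ small. Then $\beta=2$ and $b:=2-2\kappa<1/2$. We use the blocks of Section \ref{convergence} and deformation (A), with $\eta=2^{-n\vartheta}$. The plan is to put the difference of the two counterterms into $w$.

{\em Step 1. The difference of the counterterms.} Let $\gamma(z-y)$ be the covariance of the original noise mollified by $\psi^\theta$, and $c(t)$ the corresponding constant. Define measures on the forward cone by
$$K(dy)=\gamma(y)1_{\{t_y\leq T\}}G(t_y,dx_y)dt_y,\qquad K_*(dy)=t_y^{-2-b}G(t_y,dx_y)dt_y.$$
The time marginal of $K_*$ is $t^{-1-b}dt$. Only pieces of scale $\ell\geq\min(|y|,1)$ contribute to $\gamma(y)$. By Lemma \ref{moments}, each scale contributes at most $C\ell^{-a}$ to $\gamma$, and at most $C2^{-n}\ell^{-a-1}\leq C\eta\ell^{-a-\vartheta}$ to $\dot\gamma$. Since $a+\vartheta\leq2+b$, we get $|K|+\eta^{-1}|\dot K|\leq CK_*$.

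For a function $v$, let $A=\sigma'(v)$ and $B=\sigma(v)$, both extended by zero to negative times. Set
\begin{gather*}
A_y(z)=A(z)-A(z-y),\qquad B_y(z)=B(z)-B(z-y),\\
\Xi_y(z)=-A(z)B_y(z),\qquad P_y(z)=A_y(z)B_y(z-y).
\end{gather*}
Then
$$Z(\gamma,v)(z)-c(t_z)A(z)B(z)=\int\Xi_y(z)K(dy)+K\{t_y>t_z\}A(z)B(z).$$
Direct expansion gives $2\Xi_y=\Xi_{2y}+P_y+\Xi_y-\Xi_y(\cdot-y)$, which is the identity behind the sewing lemma \cite{gubinelli04}. Iterating it, we obtain
$$\int\Xi_y\,K(dy)=\int\{P_y+\Xi_y-\Xi_y(\cdot-y)\}K'(dy).$$
Here $K'=\sum_{j\geq0}2^{-j-1}K_j$, and $K_j$ is the image of $K$ under $y\mapsto2^jy$. The image of $K_*$ is $2^{jb}K_*$, so $|K'|+\eta^{-1}|\dot K'|\leq CK_*$.

The analogue of (\ref{truncated}) for equation (\ref{mild-local}) is therefore
\begin{equation}
\label{local-trunc}
v=w+\cG\Phi,\qquad w=w_0+\cG F+V,
\end{equation}
where
\begin{align*}
F(z)&=\int P_y(z)K'(dy)+K\{t_y>t_z\}A(z)B(z)-Z(k,v)(z),\\
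V(z)&=\int K'(dy)\int\Xi_y\,d(G_z-G_{z-y}).
\end{align*}

{\em Step 2. A cut-off.} Define $\rho\leq1$ by $\rho^{-b}=L^{2/\kappa}$, and let $\lambda_y=\min(1,t_y/\rho)^{1/4}$. Let $\chi$ be a test function on $\bR^m$ equal to $1$ on the unit ball. When $t_y<\rho$ and $t_z\geq t_y$, we multiply $A_y(z)$ and $B_y(z)$ by
\begin{equation}
\label{cutoff}
\chi\big((v(z)-v(z-y))/\lambda_y\big).
\end{equation}
From now on, $v$ is the solution of (\ref{local-trunc}) with this modification of $\Xi_y$ and $P_y$. As $\gamma$ is bounded for fixed $n$, it exists, is causal and is $C^1$ in $\theta$, as before. Let
$$\omega(t)=\eta+\sup_{t_z\leq t}\|\dot v(z)\|_p+\sup_{t_z,t_{z'}\leq t}\frac{\|\dot v(z)-\dot v(z')\|_p}{|z-z'|^{1/4}}.$$
This is finite by Lemma \ref{kernel}.(ii), because $\dot v$ is the image under $\cG$ of a bounded field.

Where the cut-off is present, $|\dot A_y(z)|\leq C|\dot v(z)-\dot v(z-y)|+C\lambda_y|\dot v(z)|$, and the same holds for $B_y$. Hence $A_y(z)$, $B_y(z)$ and $\Xi_y(z)$ are $O(\lambda_y+1_{\{t_z<t_y\}})$, with $\omega=\omega(t_z)$. It follows that $P_y(z)=O(\lambda_y^2+1_{\{t_z<2t_y\}})$. Since $b<1/2$, integration against $K_*$ gives
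$$F(z)=O(\rho^{-b}+t_z^{-b}).$$

We check (\ref{W}). The contribution of the times after $t_z-r$ to $\cG F(z)$ is $O(\rho^{-b}r^2+r^{2-b})$. By (\ref{mass}) and Lemma \ref{kernel}.(ii), their contribution to $V(z)$ is
$$O\Big(r^{3/2}\int_0^\infty\min(r,t)^{1/2}t^{-1-b}dt\Big)=O(r^{2-b}).$$
If $e_r\leq1$, then $\rho^{-b}r^2=e_r^{2/\kappa}\leq e_r^2$ and $r^{2-b}\leq e_r^2$. So (\ref{W}) holds, with a constant independent of $L$.

{\em Step 3. Increments.} Fix $\alpha$ with $1/4<\alpha<\min(\kappa-1/2,3/4-b)$. Let $\delta=|z-z'|\leq\rho$ and $t=t_z\geq t_{z'}$. For $\mu=G_z-G_{z'}$, the two parts of Lemma \ref{kernel} give $\sum_hh^{\kappa-1/2}\sup M_h\leq C\delta^\alpha$. By (\ref{est1}), the increment of $w_0+\cG\Phi+\cG F$ between $z$ and $z'$ has $L^p$-norm at most $C(\rho^{-b}\delta^{1/2}+L\delta^\alpha)$.

At each time, the measure $G_z-G_{z-y}-G_{z'}+G_{z'-y}$ has total variation at most $C\min(t_y,\delta)^{1/2}\leq C\delta^\alpha\min(t_y,\rho)^{1/2-\alpha}$. The function $\lambda_y+1_{[0,t_y]}$ has norm at most $C\lambda_y$ in $L^2(0,T)$. Therefore
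$$|V(z)-V(z')|\leq C\delta^\alpha\int\lambda_y\min(t_y,\rho)^{1/2-\alpha}K_*(dy)\leq C\rho^{1/2-b}(\delta/\rho)^\alpha.$$
Recall that $L=\rho^{-\kappa b/2}$. With $\nu=\min(1/2-b,\alpha-\kappa b/2)>0$, we have shown that
\begin{equation}
\label{incr}
\|v(z)-v(z')\|_p\leq C\rho^\nu(\delta/\rho)^\alpha.
\end{equation}

The same estimates apply to the derivatives, using (\ref{est2}) and the Cauchy--Schwarz inequality in time. They give
$$\|\dot v(z)-\dot v(z')\|_p\leq C_L\delta^\alpha\|\omega\|_{L^2(0,t)}.$$
Since $\dot v$ vanishes at time $0$, adding increments yields $\omega(t)\leq\eta+C_L\|\omega\|_{L^2(0,t)}$. By Gronwall's lemma, $\omega(T)\leq C_L2^{-n\vartheta}$.

{\em Step 4. Removing the cut-off.} Take $(\psi_n)$ and $\Omega_L$ as in Section \ref{convergence}. Let $v_n$ solve (\ref{mild-local}) with the mollifier $\psi_n$, and let $\hat v_n$ solve the same equation with the cut-off of Step 2. On $\Omega_L$, the field $v$ coincides on $\cC_T$ with $\hat v_n$ for $\theta=0$, and with $\hat v_{n+1}$ for $\theta=1$. By the bound on $\omega(T)$ and Kolmogorov's criterion, $\hat v_n$ converges uniformly on $\cC_T$, a.s.\ on $\Omega_L$.

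Cover $\cC_T$ by $C\rho^{-3}$ balls of radius $\rho$. Apply Kolmogorov's criterion and (\ref{incr}) on the concentric balls of radius $3\rho$. For large $p$, the probability that (\ref{cutoff}) differs from $1$ for some $z\in\cC_T$ and some $y$ is at most $C\rho^{p\nu-3}$. Outside this event the cut-off has no effect on $\cC_T$. Hence
$$P(\hat v_n\neq v_n\mbox{ on }\cC_T)\leq P(\Omega_L^c)+C\rho^{p\nu-3}.$$
If $p\nu>3$, this tends to $0$ as $L\to\infty$, uniformly in $n$. So $(v_n)$ is Cauchy in probability in $C(\cC_T)$. We conclude by interlacing, as in Section \ref{convergence}. $\Box$

\vspace{2mm}

\noindent{\bf Proof of (ii):} Let $f\in C_b^4(\bR)$ satisfy $f(x)=x$ on $[-R,R]$, where $R$ is chosen below, and set
$$\sigma(u)=\big(1,\ \cos u_1,\ \sin u_1,\ f(u_2)\cos u_1+f(u_3)\sin u_1\big).$$
The first three components of $\sigma'(u(z))\{\sigma(u(z))-\sigma(u(y))\}$ vanish. If $|u_2(z)|$ and $|u_3(z)|$ are at most $R$, the fourth equals $1-\cos(u_1(z)-u_1(y))$.

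Thus $u^\eps$ and $v^\eps$ have the same first three components. These do not depend on $f$, and $u_1^\eps=\cG X^\eps$. Let $z_0=(1,0)$. On the event that $|u_2^\eps|,|u_3^\eps|\leq R$ throughout $\cC_1$,
$$u_4^\eps(z_0)-v_4^\eps(z_0)=J^\eps:=\iint\gamma^\eps(z,y)\big\{1-\cos(u_1^\eps(z)-u_1^\eps(y))\big\}G_z(dy)G_{z_0}(dz).$$

The variable $u_1^\eps(z)-u_1^\eps(y)$ is centered Gaussian, and its variance $\Sigma^\eps(z,y)$ is bounded, by Theorem \ref{main}. So the expression in braces has mean at least $c\Sigma^\eps$ and $L^2$-norm at most $C\Sigma^\eps$. Since $\gamma^\eps\geq0$, we get $\|J^\eps\|_2\leq CEJ^\eps$. By the Paley--Zygmund inequality, $P(J^\eps\geq EJ^\eps/2)\geq c_0>0$. On the other hand, Fatou's lemma and Lemma \ref{lower}.(ii) give
$$\liminf_{\eps\to0}EJ^\eps\geq c\int_0^{c'}r^{-a}\,r^{3-a}\,r\,dr=\infty,$$
because $a\geq5/2$.

By Theorem \ref{main}, we can choose $R$ so that the event above has probability at least $1-c_0/2$ for all small $\eps$. By the same theorem, $u_4^\eps(z_0)$ converges. Hence $v_4^\eps(z_0)$ is not tight. $\Box$

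\appendix

\section{Estimates for the wave kernel}

\noindent{\bf Proof of Lemma \ref{kernel}:} Let $r=t_z-t$.

(i) Two points of the same cube are at distance at most $2h$. Hence
$$\sum_q\mu_t(q)^2\leq C\iint e^{-|x-x'|^2/h^2}\mu_t(dx)\mu_t(dx')=Ch^d\int e^{-h^2|\xi|^2/4}\frac{\sin^2(r|\xi|)}{|\xi|^2}d\xi.$$
This is at most $Ch^2$ if $d=3$, and at most $Ch^2\{1+\log_+(r/h)\}$ if $d=2$.

(ii) Let $\delta=2|z-z'|$. The density of the positive part of $\mu_t$ is at most $g(|x-x_z|)$, where
$$g(\varrho)=Cr^{-1/2}(r-\varrho)^{-1/2}\min\{1,\delta/(r-\varrho)\}1_{\{\varrho<r\}}.$$
For $r-\varrho\geq2\delta$ this follows from the mean value theorem. Otherwise we bound the positive part by the density of $G(r,\cdot)$. Now $\int g\leq C(\delta/r)^{1/2}$, so the total mass is at most $C(r\delta)^{1/2}$. A circle meets a square of side $h$ in length at most $4h$, so each square has mass at most $Ch(\delta/r)^{1/2}$. The sum of the squared masses is at most the product of these two bounds, which is $Ch\delta$. For the negative part, exchange $z$ and $z'$. $\Box$

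\vspace{2mm}

\noindent{\bf Proof of Lemma \ref{lower}:} Let $\mu$ be $G_z$ or $G_z-G_y$, with $t_z\leq1$, and let $f_\xi(t)=\cF\mu_t(\xi)$ for $|\xi|\geq1$. This function vanishes outside $[0,t_z]$, is bounded by $2/|\xi|$, and is $2$-Lipschitz on $[0,\infty)$. Integration by parts and Plancherel's theorem give
$$\int_{|\tau|>R|\xi|}|\cF f_\xi(\tau)|^2d\tau\leq CR^{-1}|\xi|^{-2}\quad\mbox{for }R\geq1.$$
Taking $R$ large, we see that
\begin{equation}
\label{implication}
\int|f_\xi|^2dt\geq c_1|\xi|^{-2}\quad\mbox{implies}\quad\int|\cF\mu(\tau,\xi)|^2|(\tau,\xi)|^{a-D}d\tau\geq c_2|\xi|^{a-d-3}.
\end{equation}

(i) For $\mu=G_z$, the hypothesis of (\ref{implication}) holds for all large $|\xi|$, and $|\xi|^{a-d-3}$ is not integrable at infinity.

(ii) Let $r=t_z-t_y$ and $1\leq r|\xi|\leq2$. For $t\in[0,t_y]$,
$$2|\xi||f_\xi(t)|=\big|b_+e^{i(t_y-t)|\xi|}-b_-e^{-i(t_y-t)|\xi|}\big|,\qquad b_\pm=e^{\pm ir|\xi|-i\xi\cdot(x_z-x_y)}-1.$$
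Here $|b_\pm|\leq2$ and $|b_+-b_-|=2\sin(r|\xi|)\geq1$. So the hypothesis of (\ref{implication}) holds when $r$ is small. We integrate over these values of $\xi$. $\Box$

\section{Moments of the blocks}

\noindent{\bf Proof of Lemma \ref{moments}:} For $q\geq2$, Rosenthal's inequality gives
$$\Big\|\int f\,dW\Big\|_q\leq C_q\big(\|f\|_{L^2(\Lambda)}+\|f\|_{L^q(\Lambda)}\big).$$
Write $\ell=\ell_i$. By the Sobolev embedding on a ball of radius $C\ell$, it suffices to show that each derivative of order $l$ of the piece has $L^q(\Omega)$-norm at most $C\ell^{-a/2-l}$ at every point.

If $j<n$, the region has bounded $\Lambda$-measure, and $|\nabla^lf_{r,y}|\leq C\ell^{-a/2-l}$ on it.

If $j=n$, then $|\nabla^l(f_{r,y}*\psi^0)|\leq C\ell^{-a/2-l}(r/\ell)^{D-a/2}$, and the same holds for $\psi^1$. Since $a<D$, the integral $\int_0^\ell(r/\ell)^{q(D-a/2)}\ell^Dr^{-D-1}dr$ is bounded for every $q\geq2$.

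For the piece of scale $1$, we use $\int_{1/16}^\infty r^{-qa/2-1}dr<\infty$. $\Box$

\end{document}
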